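# Residue rings of models of bounded arithmetic are pseudofinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** D'Aquino and Macintyre proved that the residue rings of a model of Peano Arithmetic modulo prime powers satisfy the first-order theory of the rings $\mathbb Z/p^k\mathbb Z$. We prove this, and the corresponding statement for arbitrary moduli, for models of $I\Delta_0$ with the weak pigeonhole principle, and in particular for models of $I\Delta_0+\Omega_1$. The main step is a theorem about fields: an infinite field is pseudofinite if and only if its definable sets carry finitely additive measures that respect finite covers. This also shows that infinite measurable and generalised measurable fields are pseudofinite.

## 1. Introduction

A field is *pseudofinite* if it is an infinite model of the theory of finite fields. By Ax [Ax], this holds exactly when the field is perfect, has one extension of each finite degree, and is *pseudo-algebraically closed* (PAC), meaning that every geometrically integral variety has a rational point. We identify a model $M$ of arithmetic with its associated ordered ring.

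### Previous results

Let $M\models PA$.

* Macintyre [Mac] proved that $M/pM$ is pseudofinite for every nonstandard prime $p$.
* D'Aquino and Macintyre [DM21] proved that the rings $M/p^kM$ have the same common theory as the standard rings $\mathbb Z/p^k\mathbb Z$, and that this theory is decidable.
* In [DM23] they treated arbitrary moduli. They showed that $M/nM\equiv\prod_q M/qM$, where $q$ runs over the maximal prime powers dividing $n$.

Less was known for bounded arithmetic. Recall that $I\Delta_0$ has induction for bounded formulas only, and that $\Omega_1$ asserts the totality of $x^{\lfloor\log x\rfloor}$. For $M\models I\Delta_0+\Omega_1$, D'Aquino and Macintyre [DM00] proved that $M/pM$ has exactly one extension of each finite degree. To my knowledge, the PAC property has remained open. In $PA$ it comes from Weil's theorem on curves. The elementary proofs of that theorem use objects with codes of exponential size, which need not exist in a model of $I\Delta_0+\Omega_1$.

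The same gap occurs in the model theory of fields. Scanlon [Sc] showed that a field with a nontrivial strong ordered Euler characteristic is perfect with absolute Galois group $\widehat{\mathbb Z}$. His argument also applies to measurable fields [MS]. Whether such fields must be PAC was left open. For generalised measurable fields this is [AMSW, Question 7.0.11].

### New results

Throughout, $\Delta_0$ formulas may have parameters. Let WPHP be the scheme saying that there is no $\Delta_0$-definable injection $[0,2a)\to[0,a)$ with $a>0$. Paris, Wilkie and Woods [PWW] proved WPHP in $I\Delta_0+\Omega_1$.

**Theorem A.** *Let $M\models I\Delta_0+\mathrm{WPHP}$; for example, let $M\models I\Delta_0+\Omega_1$.*

1. *If $p\in M$ is a nonstandard prime, then $M/pM$ is a pseudofinite field.*
2. *If $q>1$ is a power of a prime of $M$, then $M/qM$ satisfies every ring sentence true in all $\mathbb Z/\ell^k\mathbb Z$ with $\ell$ prime and $k\ge1$.*
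3. *For every $n>1$ in $M$, the ring $M/nM$ satisfies every ring sentence true in all $\mathbb Z/N\mathbb Z$ with $N>1$.*

Thus exactly the same complete theories of residue rings occur for $I\Delta_0+\mathrm{WPHP}$ as for true arithmetic. By the completeness theorem, $I\Delta_0+\mathrm{WPHP}$ proves every true statement "for all $n>1$, $\mathbb Z/n\mathbb Z\models\theta$", where $\theta$ is a ring sentence. The same holds with $n$ restricted to primes or to prime powers. The three common theories are decidable, by [Ax] and [DeM]. I do not settle the case of $I\Delta_0$ alone.

To state the field-theoretic result, let $K$ be an infinite field. *Definable* means definable in the ring language with parameters. A *finite-to-one* map is a definable map whose fibres have bounded finite size. For $m\ge1$, let $\mathcal D_m$ be the class of definable sets that admit a finite-to-one map to $K^m$. An *$m$-measure* is a function $\mu:\mathcal D_m\to[0,\infty)$ such that:

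* **(M1)** $\mu$ is additive on disjoint unions;
* **(M2)** $\mu(X)=d\,\mu(Y)$ whenever $Y\in\mathcal D_m$ and some definable map $X\to Y$ has all fibres of the same finite size $d\ge1$;
* **(M3)** $\mu(K^m)=1$.

**Theorem B.** *An infinite field, of any characteristic, is pseudofinite if and only if it has an $m$-measure for every $m\geq 1$.*

We assume no definability of the measures, no Fubini property for infinite fibres, and no compatibility between different $m$.

**Corollary C.** *An infinite field is pseudofinite if it is definable in a measurable structure [MS] or in a generalised measurable structure [AMSW], or if it has a nontrivial strong ordered Euler characteristic [KS].*

### Method

We obtain the main term of Weil's estimate from positivity of the measure. A Cauchy–Schwarz argument shows that quadratic character sums on the line have mean zero (§4). It follows that, for a ramified double cover of any curve, both the associated $L$-series and its reciprocal are polynomials. The series is therefore $1$ (§5). The characters of the symmetric group then handle all curves (§6).

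Several ingredients have precedents. Lemma 3.3 is essentially Scanlon's counting argument. Section 4 is in the spirit of the large sieve and of Davenport's estimates [Dav], which predate Weil's. Treating Möbius sums as quadratic character sums of discriminants is the method of Carmon and Rudnick [CR]. Section 7.3 follows Feferman and Vaught [FV], as does [DM23].

## 2. Measures

One direction of Theorem B is immediate. A pseudofinite field embeds elementarily in an ultraproduct $K^*$ of finite fields, and the standard part of $|X(K^*)|/|K^*|^m$ is an $m$-measure.

**In §§2–6, $K$ is an infinite field with an $m$-measure for every $m$.**

A function $X\to\mathbb R$ is *simple* if it has finitely many values and definable level sets. Its integral is a finite sum, so the Cauchy–Schwarz and Hölder inequalities hold. If $\pi:X\to Y$ is finite-to-one, $Y\in\mathcal D_m$, and $\varphi$ is simple, then

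$$\int_X\varphi\,d\mu=\int_Y\ \sum_{\pi(x)=y}\varphi(x)\ d\mu(y).\tag{1}$$

To see this, reduce to an indicator function and partition $Y$ by fibre size. This uses only (M1) and (M2). In particular, $\mu(X)\le d\,\mu(K^m)$ if $X$ maps definably to $K^m$ with fibres of size at most $d$.

The infinitely many disjoint sets $K^{m-1}\times\{c\}$ have equal measure, so they are null. By (1), every set with a finite-to-one map to $K^{m-1}$ is null.

We regard the $K$-points of a variety $V$ as a definable set, using a finite partition into affine pieces. If $\dim V\le m$, then $V(K)\in\mathcal D_m$ by Noether normalisation. If $\dim V<m$, then $V(K)$ is null. Thus an integral over an irreducible $m$-dimensional variety is unchanged on passing to a dense open subset.

**Lemma 2.1.** *There are $m$-measures $\mu_m$, for $m\geq1$, such that*
$$\mu_{m+n}(X\times Y)=\mu_m(X)\mu_n(Y)\qquad(X\in\mathcal D_m,\ Y\in\mathcal D_n).$$

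*Proof.* Call a sequence $(\mu_m)$ of $m$-measures *compatible* if $\mu_{m+1}(X\times K)=\mu_m(X)$ for all $m$ and all $X\in\mathcal D_m$. Given any sequence $(\nu_j)$ of $j$-measures and a nonprincipal ultrafilter $\mathcal U$, the formula
$$\mu_m(X)=\lim_{j\to\mathcal U}\nu_j(X\times K^{j-m})$$
defines a compatible sequence. The limit is finite by the bound following (1). By the same bound, the compatible sequences form a compact convex set in the topology of pointwise convergence. By the Krein–Milman theorem, this set has an extreme point $\mu=(\mu_m)$.

Let $Y\subseteq K^n$ be definable and put $\lambda=\mu_n(Y)$. Define
$$\mu'_m(X)=\mu_{m+n}(X\times Y),\qquad \mu''_m(X)=\mu_{m+n}(X\times(K^n\setminus Y)).$$
Both sequences satisfy (M1), (M2) and the compatibility identity. Their sum is $\mu$, and they give $K^m$ the masses $\lambda$ and $1-\lambda$.

If $\lambda=0$ then $\mu'=0$, and if $\lambda=1$ then $\mu''=0$. Otherwise $\mu$ is a proper convex combination of $\mu'/\lambda$ and $\mu''/(1-\lambda)$, so both equal $\mu$. In every case $\mu'=\lambda\mu$. For a general $Y\in\mathcal D_n$, apply (1) to a finite-to-one map $Y\to K^n$. ∎

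Fix such measures. Integrals over products use the measure whose index is the sum of the indices of the factors.

## 3. Euler products and the Galois group

**Lemma 3.1.** *$K$ is perfect.*

*Proof.* In characteristic $\ell>0$, the subfield $F$ of $\ell$-th powers is in definable bijection with $K$, so $\mu_1(F)=1$. If $a\notin F$, then $a+F$ is a disjoint subset of $K$ of measure $1$, which is impossible. ∎

Let $C$ be a smooth geometrically integral curve over $K$. The $K$-points of its symmetric power $C^{(n)}$ are the effective divisors of degree $n$. Let $\mathcal P_d\subseteq C^{(d)}(K)$ be the set of closed points of degree $d$. It is definable, since it is the complement of the images of the addition maps from smaller degrees.

**Lemma 3.2.** *Let $\eta$ be a real function on the closed points of $C$ that is simple on each $\mathcal P_d$. Extend it to effective divisors by $\eta(\sum n_PP)=\prod\eta(P)^{n_P}$. Then, in $\mathbb R[[T]]$,*
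$$1+\sum_{n\ge1}T^n\int_{C^{(n)}(K)}\eta\,d\mu_n=\exp\Big(\sum_{d\ge1}c_dT^d\Big),\qquad c_d=\int_{\mathcal P_d}\eta\,d\mu_d .$$

*Proof.* The nonreduced divisors form a null set. Suppose $\sum dk_d=n$. The addition map on $\prod_d\mathcal P_d^{k_d}$ is $(\prod k_d!)$-to-one away from the null set of tuples with a repeated entry. Its image there consists of the reduced divisors with $k_d$ points of degree $d$ for each $d$. By (1) and Lemma 2.1, these divisors contribute $\prod_d c_d^{k_d}/k_d!$. Now sum over all $(k_d)$. ∎

**Lemma 3.3.** *$K$ has exactly one extension of each finite degree in $\overline K$, and $\operatorname{Gal}(\overline K/K)\cong\widehat{\mathbb Z}$.*

*Proof.* Apply Lemma 3.2 with $C=\mathbb A^1$ and $\eta=1$. Since $C^{(n)}=\mathbb A^n$, the left side is $1/(1-T)$. So the set of monic irreducible polynomials of degree $d$ has measure $1/d$. In particular, it is nonempty.

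Let $L/K$ have degree $d$, and identify $L$ with $K^d$. The elements that do not generate $L$ lie in finitely many proper subspaces. On the generators, the minimal polynomial map is $|\operatorname{Aut}(L/K)|$-to-one. Its image therefore has measure $1/|\operatorname{Aut}(L/K)|\ge1/d$.

Nonisomorphic extensions have disjoint images. Hence $L/K$ is Galois and is the only extension of degree $d$. A finite group with at most one subgroup of each order is cyclic, which gives the last assertion. ∎

Fix a topological generator $\sigma$ of $\operatorname{Gal}(\overline K/K)$. We shall use the standard fact that, for a perfect field with absolute Galois group $\widehat{\mathbb Z}$, the norm from every finite extension is surjective [Se, XIII, §2].

## 4. Quadratic character sums on the line

Define $\chi:K\to\{0,\pm1\}$ so that $1+\chi(a)$ is the number of solutions in $K$ of
$$y^2=a\quad(\operatorname{char}K\ne2),\qquad\qquad y^2+y=a\quad(\operatorname{char}K=2).$$
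Since $K$ has exactly one quadratic extension, $\chi$ is a nontrivial multiplicative character in the first case and a nontrivial additive character in the second.

Call $R\in K(x)$ *nondegenerate* if $y^2-R$, respectively $y^2+y+R$, is irreducible over $\overline K(x)$. Put $\chi(R(x))=0$ at poles of $R$. Definable families of polynomials or rational functions are understood to have bounded degree.

**Proposition 4.1.** *Let $B\in\mathcal D_m$, and let $(R_b)_{b\in B}$ be a definable family of nondegenerate rational functions. Then*
$$\int_{B\times K}\chi(R_b(x))\,d\mu_{m+1}=0 .$$

*Proof.* **Step 1: normalisation.** Changing the integrand definably at boundedly many $x$ for each $b$ does not affect the integral.

If $\operatorname{char}K\neq2$, remove square factors. We may then assume $R_b=\lambda_bf_b$, with $\lambda_b\in K^\times$ and $f_b$ a monic, squarefree, nonconstant polynomial.

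If $\operatorname{char}K=2$, first substitute $c+1/x$ for $x$, where $c$ is the first non-pole of $R_b$ in a fixed, sufficiently long, finite list of elements of $K$. Now $R_b$ has no pole at infinity. Suppose it has a pole of even order $2j$ at a monic irreducible polynomial $w$. Since $K[x]/(w)$ is perfect, there is a unique polynomial $a$ with $\deg a<\deg w$ and $a^2\equiv w^{2j}R_b \pmod w$. Adding $(a/w^j)^2+a/w^j$ to $R_b$ lowers the order of this pole. It affects no other pole, and it preserves $\chi(R_b(x))$ away from the poles. After boundedly many such steps, all poles have odd order. By nondegeneracy, at least one pole remains. Let $f_b$ be the monic denominator of $R_b$.

These operations are definable in $b$. After partitioning $B$, we may assume in either case that $e=\deg f_b\ge1$ is constant. Put $N=4e$, and identify $K^N$ with the set of monic polynomials of degree $N$.

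Let $P\in K^N$ have roots $a_1,\dots,a_N\in\overline K$, listed with multiplicity, and let $t\in K$. If $P$ is coprime to $f_b(x+t)$, put
$$\Phi(b,t,P)=\begin{cases}\chi\big(\prod_iR_b(a_i+t)\big)&\text{if }\operatorname{char}K\ne2,\\[2pt] \chi\big(\sum_iR_b(a_i+t)\big)&\text{if }\operatorname{char}K=2.\end{cases}$$
Otherwise put $\Phi(b,t,P)=0$. This is a simple function.

**Step 2: orthogonality.** Let $s,t:B\to K$ be definable functions such that $f_b(x+s(b))$ and $f_b(x+t(b))$ are coprime for every $b$. We claim that
$$\int_{B\times K^N}\Phi(b,s(b),P)\,\Phi(b,t(b),P)=0.\tag{2}$$

Put $g_b=f_b(x+s(b))f_b(x+t(b))$. Let $Q_b=g_b$ if $\operatorname{char}K\ne2$, and $Q_b=g_b^2$ otherwise. Identify $A_b=K[x]/(Q_b)$ with $K^k$, where $k=\deg Q_b\le N$. We shall construct, definably in $b$:

* a multiplicative function $\varepsilon_b:A_b\to\{0,\pm1\}$ such that the integrand in (2) equals $\varepsilon_b(P\bmod Q_b)$;
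* a nonempty set $S_b\subseteq A_b^\times$, of bounded finite size, on which $\varepsilon_b=-1$.

These suffice. By division with remainder, the integral in (2) equals $J=\int_{B\times K^k}\varepsilon_b(u)$. Let $\widetilde B=\{(b,v):v\in S_b\}$. Using (1), and then the definable bijection $(b,v,u)\mapsto(b,v,vu)$, we get
$$J=\int_{\widetilde B\times K^k}\frac{\varepsilon_b(u)}{|S_b|}=\int_{\widetilde B\times K^k}\frac{\varepsilon_b(vu)}{|S_b|}=-J.$$

*Construction in characteristic different from $2$.* Put $\varepsilon_b(u)=\chi(\mathrm N_{A_b/K}u)$. Since $\deg g_b$ is even, $\prod_i g_b(a_i)=\mathrm N_{A_b/K}(P)$. The remaining factor $\lambda_b^{2N}$ is a square, so the integrand is $\varepsilon_b(P)$.

The algebra $A_b$ is étale of degree $k$. By Lemma 3.3 there are only finitely many such algebras up to isomorphism. By surjectivity of norms, we can choose in each of them a unit of nonsquare norm. Let $\Pi\in K[X]$ be a nonzero polynomial vanishing at all the chosen units. Take
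$$S_b=\{u\in A_b:\Pi(u)=0,\ \varepsilon_b(u)=-1\}.$$
This set is nonempty and has at most $(\deg\Pi)^k$ elements.

*Construction in characteristic $2$.* Drop $b$ from the notation, and put $G=R(x+s)+R(x+t)$. This function has denominator $g$, all its poles have odd order, and $G(\infty)=0$. For $u\in K[x]$ coprime to $g$, define
$$\rho(u)=\sum_{\alpha\in\overline K,\ g(\alpha)=0}\operatorname{Res}_\alpha\Big(G\,\frac{u'}{u}\,dx\Big).$$
This is the coefficient of $x^{2e-1}$ in the remainder of $(gG)u'u^{-1}$ modulo $g$. It therefore lies in $K$ and is definable. Since $Q'=0$, it depends only on $u\bmod Q$. Also $\rho(uv)=\rho(u)+\rho(v)$.

Put $\varepsilon=\chi\circ\rho$ on units and $\varepsilon=0$ elsewhere. If $P$ is coprime to $g$, then $G\,P'P^{-1}dx$ has no residue at infinity. The residue theorem gives $\rho(P)=\sum_iG(a_i)$, so the integrand is $\varepsilon(P)$.

Let $w$ be a monic irreducible factor of $g$, and let $j$ be its multiplicity, which is odd. For $0\le i<\deg w$ and $\lambda\in K$, define $u_{w,i,\lambda}\in A^\times$ by
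$$u\equiv1+\lambda x^iw^j\pmod{w^{2j}},\qquad u\equiv1\pmod{Q/w^{2j}}.$$
At a root $\alpha$ of $w$, the form $G\,u'u^{-1}dx$ has residue $\lambda\alpha^i(w^jG)(\alpha)$, because $j$ is odd. At the other roots of $g$ it is regular. Hence
$$\rho(u_{w,i,\lambda})=\lambda\operatorname{Tr}_{(K[x]/(w))/K}(x^iw^jG).$$
The trace form is nondegenerate and $w^jG$ is nonzero modulo $w$, so this trace is nonzero for some $i$. Fix $c\in K$ with $\chi(c)=-1$, and let $S$ consist of all the $u_{w,i,\lambda}$ at which $\rho$ takes the value $c$. Then $1\le|S|\le2e$. This proves (2).

**Step 3: one moment vanishes.** Write
$$I_j=\int_{B\times K^j}\prod_{i=1}^j\chi(R_b(x_i)).$$
Fix $r\ge1$. The polynomials $f_b(x+s)$ and $f_b(x+t)$ are coprime unless $s-t$ is one of at most $e^2$ differences of roots of $f_b$. Choosing greedily from a fixed list of $re^2$ elements of $K$, we obtain definable functions $t_1,\dots,t_r$ such that the $f_b(x+t_j(b))$ are pairwise coprime. Put $\Phi_j(b,P)=\Phi(b,t_j(b),P)$.

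Let $\Sigma\subseteq K^N$ be the set of polynomials with $N$ distinct roots in $K$. The map from ordered tuples of distinct roots onto $\Sigma$ is $N!$-to-one. After translating the roots by $t_j(b)$, we find
$$\int_{B\times\Sigma}\Phi_j=\frac{I_N}{N!}\qquad(1\le j\le r).$$
By Cauchy–Schwarz and (2),
$$\Big(\frac{rI_N}{N!}\Big)^2\le\mu_m(B)\int_{B\times K^N}\Big(\sum_{j=1}^r\Phi_j\Big)^2\le r\,\mu_m(B)^2 .$$
Since $r$ is arbitrary and $N$ is fixed, $I_N=0$.

**Step 4: the first moment vanishes.** For $r\geq N$, define on $B\times K^r$ the function
$$F=\frac1r\sum_{i=1}^r\chi(R_b(x_i)).$$
Then $\int F=I_1$. In the expansion of $\int F^N$, each term with $N$ distinct indices vanishes, because $I_N=0$. The other terms make up a proportion at most $\binom N2/r$ of all terms. Since $N$ is even, Hölder's inequality gives
$$I_1^N\le\mu_m(B)^{N-1}\int F^N\le\binom N2\frac{\mu_m(B)^N}{r}.$$
Letting $r\to\infty$ gives $I_1=0$. ∎

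For a finite étale $K$-scheme $X$, let $\operatorname{sg}(X)$ be the sign of the permutation $\sigma$ of $X(\overline K)$.

**Corollary 4.2.** *Let $H$ be a geometrically integral $K$-variety of dimension $m\geq1$, and let $\Omega$ be an algebraic closure of $K(H)$. Let $X\to U$ be a finite étale cover of a dense open set $U\subseteq H\times\mathbb A^1$. Suppose that some element of the absolute Galois group of $\Omega(t)$ acts on the geometric generic fibre of $X\to U$ as an odd permutation. Then*
$$\int_{U(K)}\operatorname{sg}(X_u)\,d\mu_{m+1}(u)=0 .$$

*Proof.* The sign of the monodromy defines an étale double cover $W\to U$. We have $\operatorname{sg}(X_u)=1$ exactly when $u$ lifts to $W(K)$. After shrinking $U$, the cover $W$ has an equation $y^2=R$, or $y^2+y=R$ in characteristic $2$, with $R\in K(H)(t)$.

By hypothesis this equation is irreducible over $\Omega(t)$. Absolute irreducibility is preserved under specialisation on a dense open set (the Bertini–Noether theorem [FJ, Proposition 9.4.3]). So $R_b$ is defined and nondegenerate for all $b$ in a dense open subset of $H$. Since $\operatorname{sg}(X_{(b,t)})=\chi(R_b(t))$ outside a null set, Proposition 4.1 applies. ∎

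## 5. Ramified double covers

In §§5–6, *curve* means a smooth projective geometrically integral curve over $K$.

**Proposition 5.1.** *Let $\pi:Y\to C$ be a separable morphism of curves of degree $2$ that is ramified at some point. Then $\mu_1(Y(K))=\mu_1(C(K))$.*

*Proof.* For a closed point $P$ of $C$, let $\eta_+(P)$ be $1$, $-1$ or $0$ according as $P$ is split, inert or ramified in $Y$. Put $\eta_-(P)=-\eta_+(P)$, and extend both functions multiplicatively to effective divisors.

The element $\sigma$ acts on the geometric points of a closed point of degree $d$ as a $d$-cycle. Above a split point it acts as two $d$-cycles, and above an inert point as one $2d$-cycle. Thus, for a reduced divisor $D$ of degree $n$ that avoids the branch locus,
$$\eta_+(D)=\operatorname{sg}(\pi^{-1}D),\qquad \eta_-(D)=(-1)^n\operatorname{sg}(D\sqcup\pi^{-1}D).\tag{3}$$
In particular, $\eta_\pm$ are simple on each $\mathcal P_d$. With $c_d=\int_{\mathcal P_d}\eta_+$, Lemma 3.2 gives
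$$L_\pm(T):=1+\sum_{n\ge1}T^n\int_{C^{(n)}(K)}\eta_\pm=\exp\Big(\pm\sum_{d\geq1}c_dT^d\Big).$$

We shall show that both $L_+$ and $L_-$ are polynomials. Since $L_+L_-=1$, both are then constant, and so $c_1=0$. By (1), $c_1=\mu_1(Y(K))-\mu_1(C(K))$, so this proves the proposition.

Let $\gamma$ be the genus of $C$, and fix $n\ge2\gamma+1$. By Riemann–Roch, the spaces $H^0(C,\mathcal O(D))$ form a vector bundle of rank $n+1-\gamma$ over $C^{(n)}$. Let $H$ be the open subset of its total space consisting of the pairs $(D,h)$ such that $h$ has pole divisor exactly $D$. Every geometric fibre of $H\to C^{(n)}$ is nonempty, because $|D|$ has no base point. Thus $H$ is geometrically integral. It is the variety of morphisms $h:C\to\mathbb P^1$ of degree $n$. Write $h^*t\in C^{(n)}$ for the fibre of $h$ over $t$.

For every simple function $\varphi$ on $C^{(n)}(K)$,
$$\int_{C^{(n)}(K)}\varphi=\int_{H(K)\times K}\varphi(h^*\infty)=\int_{H(K)\times K}\varphi(h^*t).\tag{4}$$
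The first equality follows from Zariski local triviality of the bundle and Lemma 2.1. The second follows from the definable bijection $(h,t)\mapsto(1/(h-t),t)$.

Let $P_0\in C(\overline K)$ be a branch point of $\pi$. Consider the following open condition on $h\in H_{\overline K}$: the fibre of $h$ through $P_0$ is reduced and contains no other branch point of $\pi$. Some $h$ satisfies it, since the pole divisor of $h$ can be prescribed. Hence it holds for the generic morphism $h_0\in H(\Omega)$, where $\Omega=\overline{K(H)}$. In particular, $h_0$ is separable.

It follows that the pairs $(h,t)$ for which $h^*t$ is reduced and avoids the branch locus form a dense open set $U\subseteq H\times\mathbb A^1$. Over $U$ we have finite étale covers $X_1$ and $X_2$, with fibres $h^*t$ and $\pi^{-1}(h^*t)$. Over $\Omega(t)$ these are the generic fibres of
$$h_0:C_\Omega\to\mathbb P^1_\Omega\qquad\text{and}\qquad h_0\pi:Y_\Omega\to\mathbb P^1_\Omega .$$

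Pass to the completion of $\Omega(t)$ at $h_0(P_0)$. The first cover splits completely. The second splits into $2n-2$ trivial factors and one separable quadratic field extension. So some inertia element acts trivially on the first fibre and as a transposition on the second.

Corollary 4.2 therefore applies to both $X_2$ and $X_1\sqcup X_2$. By (3) and (4), the coefficient of $T^n$ vanishes in both $L_+$ and $L_-$. This holds for every $n\ge2\gamma+1$, as required. ∎

## 6. Proof of Theorem B

The following lemma is classical; compare [Ful].

**Lemma 6.1.** *Every curve $C$ has a separable $K$-morphism $h:C\to\mathbb P^1$, of some degree $n\ge3$, whose Galois closure $Z\to\mathbb P^1$ is geometrically integral with group $S_n$. Moreover, $h$ can be chosen so that each transposition fixes a point of $Z(\overline K)$.*

*Proof.* Let $\gamma$ be the genus. Choose a $K$-rational divisor $E$ of degree $n\ge2\gamma+4$. By Riemann–Roch, an effective geometric divisor of degree $j\le4$ imposes $j$ independent conditions on $|E|$. So the nonreduced members of $|E|$ form a proper closed subset. The members containing a divisor of the form $3P$ or $2P+2Q$ form a closed subset of codimension at least $2$.

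A general line in $|E|$ has no base point, is not contained in the first subset, and misses the second. Since $K$ is infinite, some such line is defined over $K$. It gives a separable map $h$ whose geometric fibres each have at most one ramified point, of index $2$.

As in the proof of Proposition 5.1, each nontrivial inertia group is generated by a transposition. The geometric monodromy group is transitive. It is generated by the inertia groups, because $\mathbb P^1_{\overline K}$ has no nontrivial connected finite étale cover. A transitive group generated by transpositions is $S_n$. Hence the arithmetic and geometric monodromy groups both equal $S_n$, and $Z$ is geometrically integral. Some transposition fixes a point of $Z(\overline K)$, and all transpositions are conjugate. ∎

**Proposition 6.2.** *Every curve $C$ satisfies $\mu_1(C(K))=1$.*

*Proof.* Take $h$ and $Z$ as in Lemma 6.1. For $t\in K$ outside the branch locus, choose $z\in Z(\overline K)$ above $t$ and write $\sigma z=F_tz$ with $F_t\in S_n$. The conjugacy class of $F_t$ is given by the degrees of the closed points in $h^*t$, so it depends definably on $t$.

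For a real class function $\psi$ on $S_n$, put
$$\nu(\psi)=\int_K\psi(F_t)\,d\mu_1(t),\qquad \nu_0(\psi)=\frac1{n!}\sum_{g\in S_n}\psi(g).$$
For $\Gamma\le S_n$, let $\psi_\Gamma=\operatorname{Ind}_\Gamma^{S_n}1$. The $K$-points of $Z/\Gamma$ above $t$ are the $\sigma$-stable $\Gamma$-orbits in the fibre of $Z$, and there are $\psi_\Gamma(F_t)$ of them. By (1),
$$\mu_1((Z/\Gamma)(K))=\nu(\psi_\Gamma).\tag{5}$$

Suppose $\Gamma$ contains a transposition, and put $\Gamma^+=\Gamma\cap A_n$. That transposition induces the involution of the double cover $Z/\Gamma^+\to Z/\Gamma$. It has a fixed point, so this cover is ramified. Proposition 5.1 and (5) give
$$\nu(\operatorname{sgn}\cdot\psi_\Gamma)=\nu(\psi_{\Gamma^+}-\psi_\Gamma)=0.$$
Also $\nu_0(\operatorname{sgn}\cdot\psi_\Gamma)=0$, since this is the average of $\operatorname{sgn}$ over $\Gamma$.

Now let $\Gamma$ run over the Young subgroups $S_\lambda$, for the partitions $\lambda$ of $n$. The function $\psi_{S_\lambda}$ is nonzero on a cycle type exactly when that type refines $\lambda$. By triangularity, the functions $\operatorname{sgn}\cdot\psi_{S_\lambda}$ form a basis of the class functions. Every $S_\lambda$ except the trivial group contains a transposition. So all but one of these basis elements lie in both $\ker\nu$ and $\ker\nu_0$. Since $\nu(1)=\nu_0(1)=1$, it follows that $\nu=\nu_0$.

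Finally, $C=Z/S_{n-1}$, so (5) gives $\mu_1(C(K))=\nu_0(\psi_{S_{n-1}})=1$. ∎

Finite sets are null, so every curve has infinitely many $K$-points. Since $K$ is perfect, every absolutely irreducible plane curve has a smooth projective model, and so it too has infinitely many $K$-points. This implies that $K$ is PAC [FJ, Theorem 11.2.3]. By Lemmas 3.1 and 3.3 and Ax's characterisation, $K$ is pseudofinite. **This proves Theorem B.** ∎

## 7. Applications

We use Tarski's theorem [W, Theorem 9.1]. In a commutative monoid $S$, write $a\preceq b$ if $a+c=b$ for some $c$. The theorem says that if $e\in S$ satisfies $(k+1)e\not\preceq ke$ for all $k\in\mathbb N$, then there is an additive map $S\to[0,\infty]$ sending $e$ to $1$.

**Lemma 7.1.** *Let $K$ be an infinite field. Let $X\mapsto[X]$ be a map from its definable sets to a commutative monoid. Suppose that this map is additive on disjoint unions, and that $[X]=d[Y]$ for every definable $d$-to-one surjection $X\to Y$. If $(k+1)[K^m]\not\preceq k[K^m]$ for all $k\geq0$ and $m\geq1$, then $K$ is pseudofinite.*

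*Proof.* Fix $m$, and compose $[\,\cdot\,]$ with the map given by Tarski's theorem for $e=[K^m]$. The result satisfies (M1)–(M3). It is finite on $\mathcal D_m$, as one sees by partitioning $K^m$ according to fibre size. Now apply Theorem B. ∎

*Proof of Corollary C.* In a measurable structure, define $\mu_m(X)=\operatorname{meas}(X)/\operatorname{meas}(K)^m$ if $\dim X=m\dim K$, and $\mu_m(X)=0$ for the other $X\in\mathcal D_m$, which have smaller dimension. The additivity and Fubini axioms make this an $m$-measure.

In the other two cases, the given size function $[\,\cdot\,]$ is by definition additive and satisfies the $d$-to-one rule. Put $e=[K^m]\ge1>0$.

A strong ordered Euler characteristic takes values in the nonnegative part of a partially ordered ring. There $(k+1)e+c=ke$ would give $e+c=0$, which is impossible.

A generalised measure takes values in a *measuring semiring*. This is an ordered semiring with least element $0$, in which $x<y$ implies $x+z<y+z$ whenever each of $y,z$ is bounded by a finite multiple of the other. Taking $x=0$, $y=e$ and $z=ke$ gives $ke<(k+1)e$ for $k\ge1$, and the case $k=0$ is clear.

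So Lemma 7.1 applies in both cases. ∎

For the rest of the paper, let $M\models I\Delta_0+\mathrm{WPHP}$. We use the elementary arithmetic of $I\Delta_0$ (see [HP]): division with remainder, Bézout's identity, the existence of prime divisors, and the existence of maxima of nonempty bounded $\Delta_0$ sets.

Represent $M/nM$ on $[0,n)$. For each fixed ring formula $\theta$, the relation $M/nM\models\theta(\bar a)$ is then $\Delta_0$ in $n$ and $\bar a$.

### 7.1. Prime moduli: proof of Theorem A(1)

Let $p$ be a nonstandard prime. Then $K=M/pM$ is a field of characteristic $0$. Let $S$ be the monoid of bounded $\Delta_0$ subsets of $M_{\ge0}$, modulo bijections with $\Delta_0$ graph, under disjoint union. Expansion in base $p$ identifies a definable set $X\subseteq K^r$ with a $\Delta_0$ subset of $[0,p^r)$. This defines $[X]\in S$, additively in $X$.

Suppose $X\to Y$ is a definable $d$-to-one surjection. Taking the $i$-th smallest element of each fibre splits $X$ into $d$ sets, each $\Delta_0$ and in $\Delta_0$ bijection with $Y$. So $[X]=d[Y]$.

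Let $e=[K^m]$, and suppose $(k+1)e\preceq ke$ for a standard $k$. Then $k\ge1$, and iterating gives $2ke\preceq ke$. This yields a $\Delta_0$ injection $[0,2kp^m)\to[0,kp^m)$, contrary to WPHP. By Lemma 7.1, $K$ is pseudofinite. ∎

### 7.2. Prime powers: proof of Theorem A(2)

An element $q\ge1$ is a *power of* the prime $p$ if every divisor of $q$ greater than $1$ is divisible by $p$. This is a $\Delta_0$ condition. In $I\Delta_0$, the powers of $p$ are closed under products and positive divisors, and on them divisibility agrees with the order. Every nonzero element is uniquely a power of $p$ times an element prime to $p$.

Theorem A(2) follows from the next statement. We use henselisation in place of the elementary end extensions of [DM21].

**Proposition 7.2.** *Let $q>1$ be a power of $p$, and let $\theta$ be a ring sentence true in $M/qM$. If $p$ is standard, then $\theta$ holds in some $\mathbb Z/p^k\mathbb Z$ with $k\geq1$. If $p$ is nonstandard, then for infinitely many primes $\ell$ it holds in some $\mathbb Z/\ell^k\mathbb Z$ with $k\geq1$.*

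*Proof.* The localisation $O=M_{(p)}$ is a valuation ring with residue field $M/pM$. By Bézout's identity, $O/qO=M/qM$. The nonnegative values are those of the powers of $p$, and $v(p)$ is the least positive value.

Let $a$ be a power of $p$, and let $d\ge1$ be standard. Take the largest power $y$ of $p$ with $y^d\le a$. Then $a/y^d$ is a power of $p$ smaller than $p^d$. Hence $v(a)=d\,v(y)+j\,v(p)$ for some $0\le j<d$. So the value group is a $\mathbb Z$-group.

Next we check that the local ring $M/qM$ is henselian. Let $f\in M[X]$ have standard degree, and suppose $p\mid f(a)$ and $p\nmid f'(a)$. Take the largest $q'$ with $p\mid q'\mid q$ for which
$$\exists x<q'\ \big(x\equiv a \!\!\pmod p\ \text{ and }\ q'\mid f(x)\big).$$
If $q'\ne q$, then $pq'\mid q$. Choose $y<p$ with $f(x)/q'+yf'(x)\equiv0\pmod p$. Then $x+q'y$ witnesses the same condition for $pq'$, a contradiction. So $q'=q$, and simple roots lift.

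The henselisation $O^h$ is a valuation ring with the same value group and residue field as $O$. Henselisation of local rings commutes with quotients, so
$$O^h/qO^h\cong(O/qO)^h\cong M/qM .$$
Thus $O^h$ satisfies the ring sentence $\theta^*$ saying that $\theta$ holds in the quotient by some nonzero nonunit.

We now use two forms of the Ax–Kochen–Ershov theorem [AK].

* A henselian valued field of characteristic $0$ with residue field $\mathbb F_p$, value group a $\mathbb Z$-group, and $v(p)$ least positive is elementarily equivalent to $\mathbb Q_p$.
* In residue characteristic $0$, the theory of a henselian valued field is determined by the theories of its residue field and value group.

If $p$ is standard, the first form gives $O^h\equiv\mathbb Z_p$, so $\mathbb Z_p\models\theta^*$.

If $p$ is nonstandard, then $M/pM$ is pseudofinite of characteristic $0$, by Theorem A(1). Every such field is elementarily equivalent to a nonprincipal ultraproduct $\prod_{\mathcal U}\mathbb F_\ell$ of prime fields [Ax]. The second form gives $O^h\equiv\prod_{\mathcal U}\mathbb Z_\ell$. So $\mathbb Z_\ell\models\theta^*$ for infinitely many $\ell$. ∎

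### 7.3. All moduli: proof of Theorem A(3)

Fix $n>1$. Let $I$ be the $\Delta_0$ set of prime powers $q>1$ such that $q\mid n$ and $\gcd(q,n/q)=1$. Distinct members of $I$ belong to distinct primes. We need two facts.

**(a)** *If every $q\in I$ divides $x$, then $n\mid x$.*

Otherwise, take a prime $p$ dividing $n/\gcd(n,x)$, and let $q$ be the $p$-part of $n$. Then $q\mid\gcd(n,x)$, so $pq\mid n$, a contradiction.

**(b)** *If $\varphi$ is $\Delta_0$ and $\forall q\in I\ \exists y<q\ \varphi(q,y)$, then $\exists x<n\ \forall q\in I\ \varphi(q,x\bmod q)$.*

Apply $\Delta_0$ induction on $z$ to the formula
$$\exists x<n\ \forall q\le z\ \big(q\in I\to\varphi(q,x\bmod q)\big).$$
At a new $q\in I$, Bézout's identity lets us prescribe $x$ modulo $q$ without changing it modulo $n/q$. This preserves the earlier conditions, since every other member of $I$ divides $n/q$.

Now use the finite relational language of the graphs of the ring operations and constants. For a $k$-tuple $\bar a$ in $M/nM$, define the *$r$-colour* of $q\in I$ to be the type of $\bar a\bmod q$ in $M/qM$, restricted to formulas of quantifier rank at most $r$. There is a finite number $c(r,k)$ of possible colours. Each is described by one formula of rank at most $r$, so each colour class is $\Delta_0$.

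Say that two sets have *the same size up to $t$* if they have equal size or both have at least $t$ elements. Put
$$t(0,k)=1,\qquad t(r+1,k)=c(r,k+1)\,t(r,k+1).$$

**Claim.** *Let $(M',n',\bar a')$ be another such triple. Suppose corresponding $r$-colour classes have the same size up to $t(r,k)$. Then $(M/nM,\bar a)$ and $(M'/n'M',\bar a')$ satisfy the same formulas of rank at most $r$.*

*Proof.* We use induction on $r$. By (a), an atomic formula holds in $M/nM$ exactly when it holds modulo every $q\in I$. This gives the case $r=0$.

Assume the hypothesis for $r+1$, and let $b\in M/nM$. Write $c=c(r,k+1)$ and $t=t(r,k+1)$. Let $J$ be an $(r+1)$-colour class for $\bar a$, and let $J'$ be the corresponding class for $\bar a'$. The $r$-colours for $(\bar a,b)$ split $J$ into at most $c$ nonempty pieces. We split $J'$ into corresponding $\Delta_0$ pieces of the same sizes up to $t$, as follows.

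* If $|J|<ct$, then $|J'|=|J|$, and we copy the partition.
* Otherwise $|J'|\ge ct$, and some piece $J_0$ of $J$ has at least $t$ elements. Assign $\min(|J_i|,t)$ elements of $J'$ to each other piece $J_i$. Assign the remaining elements, of which there are at least $t$, to $J_0$.

Suppose $q'\in J'$ has been assigned the colour described by $\tau(\bar x,y)$. The formula $\exists y\,\tau$ belongs to the common $(r+1)$-colour of $J$ and $J'$. So some $y\in M'/q'M'$ realises $\tau$ over $\bar a'\bmod q'$. By (b), a single $b'\in M'/n'M'$ realises all the assigned colours at once.

The induction hypothesis now applies to $(\bar a,b)$ and $(\bar a',b')$. The argument is symmetric in the two rings, so the Ehrenfeucht–Fraïssé criterion proves the claim. ∎

Finally, let $\theta$ be a sentence of rank $r$ that is true in $M/nM$. From each $r$-colour class $J$ for the empty tuple, select $\min(|J|,t(r,0))$ elements. This selects finitely many prime powers.

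By Proposition 7.2, we can replace each of them by a standard prime power of the same colour, in such a way that the underlying primes are distinct. To do so, keep the primes that are already standard, and choose new primes for the others.

Let $N$ be the product of these standard prime powers. The Claim, applied with $M'=\mathbb Z$ and $n'=N$, gives $\mathbb Z/N\mathbb Z\models\theta$. So every sentence true in $M/nM$ is true in some $\mathbb Z/N\mathbb Z$ with $N>1$. This is equivalent to Theorem A(3). ∎
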